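\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{\mathfrak c}
\newcommand{\dd}{\mathfrak d}
\newcommand{\BB}{\mathcal B}
\newcommand{\data}{\textnormal{\texttt{data}}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{Schauder estimates beyond the double phase threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
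\subjclass[2020]{49N60, 35J60}
\keywords{Regularity, nonuniform ellipticity, Schauder estimates, counterexamples}

\begin{document}

\begin{abstract}
Minimizers of $\int\cc(x)F(Dw)\dx$, with a positive $\alpha$-H\"older coefficient and a $(p,q)$-elliptic integrand, have H\"older continuous gradient in a range strictly larger than $q/p\le1+\alpha/n$. If $F$ is radial, or is doubling together with its conjugate, bounded minimizers are regular for all $p,q,\alpha$. A counterexample shows that this fails for general $F$, and that the largest admissible gap $q-p$ is of order $\alpha$ as $\alpha\to0$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

This paper concerns the range of validity of Schauder estimates for the basic nonuniformly elliptic integral
\begin{equation}\label{model}
\begin{cases}
\displaystyle\ \mathcal S(w,\Omega):=\int_\Omega\cc(x)F(Dw)\dx,\qquad 0<\nu\le\cc(\cdot)\le L,\\[6pt]
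\ |\cc(x)-\cc(y)|\le L|x-y|^\alpha,\qquad\alpha\in(0,1].
\end{cases}
\end{equation}
Here $\Omega\subset\R^n$ is open and bounded, $n\ge2$, and $w$ is scalar. For large $|z|$, the eigenvalues of $D^2F(z)$ lie between multiples of $|z|^{p-2}$ and $|z|^{q-2}$. When $p=q$, the gradient of a minimizer is H\"older continuous by the work of Giaquinta \& Giusti \cite{GG} and Manfredi \cite{Man}. The study of the case $p<q$ goes back to Marcellini \cite{Mar}, but merely H\"older coefficients were first treated by De Filippis \& Mingione \cite[Theorem 2]{DM1}, under the bound $q/p\le1+\alpha^2/(5n^2)$. In \cite{DM2} they reached
\begin{equation}\label{old}
\frac qp<1+\frac\alpha n\,.
\end{equation}
To our knowledge this is the best bound in the literature for \eqref{model}. For developments at nearly linear growth, see \cite{DDH}.

The theorem of \cite{DM2} covers general integrands $F(x,z)$, and its sharpness refers to the double phase integrand $|z|^p+a(x)|z|^q$, with $0\le a\in C^{0,\alpha}$. By \cite{ELM,FMM,BDS}, this integrand can exhibit the Lavrentiev phenomenon as soon as
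\begin{equation}\label{dp}
q>p+\alpha\max\left\{1,\frac{p-1}{n-1}\right\},
\end{equation}
while below that threshold its bounded minimizers are regular \cite{CM,HO}. These examples need a coefficient that vanishes, and they say nothing about \eqref{model}. The only obstruction we know of for \eqref{model} is the autonomous one of \cite{Gia,Mar,Hong}: minimizers can be unbounded when
\begin{equation}\label{bdd}
\frac1p-\frac1q\le\frac1{n-1}
\end{equation}
fails. It is therefore natural to ask whether \eqref{bdd}, in which $\alpha$ does not appear, already suffices for the Schauder theory of \eqref{model}. We prove the following.
\begin{itemize}
\item Under the structure assumptions of \cite[Theorem 2]{DM1} alone, \eqref{old} can be improved for every $n,p,\alpha$. For bounded minimizers the new range always reaches into the region \eqref{dp}, and for $p\ge2$ it contains $q/p\le1+4\alpha/n$ (Theorem \ref{t1}).
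\item If $F$ satisfies the usual $\Delta_2$ and $\nabla_2$ conditions, with any anisotropy, or if $F$ is radial, then \eqref{bdd} suffices for every $\alpha>0$. In the first class this range is optimal when $q\ge2$ (Theorem \ref{t2}).
\item For general $F$, condition \eqref{bdd} does not suffice, even in the plane. There are bounded, non-Lipschitz minimizers with $q/p-1$ comparable to $\alpha$ (Theorem \ref{t3}).
\end{itemize}

The regularity proof does not use frozen problems, difference quotients of the minimizer, or an approximation of the functional. It goes as follows.
\begin{itemize}
\item We project the minimizer $u$ on the set of functions whose gradient lies in a convex set $K$. Lipschitz truncations are a known route to higher integrability \cite{Lew,Sch}. The advantage of a projection is that it obeys an inequality, with no constant in it, for every convex integrand. The mechanism goes back to Brezis \& Stampacchia \cite{BrS}; see Section \ref{sproj}.
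\item The coefficient and the cut-off function are built into the weight that defines the projection. Comparing $u$ with its projection then gives an inequality between tails of the energy (Section \ref{stail}). It uses only the convexity of $F$, and the ellipticity ratio does not enter.
\item Iterating this inequality gives $Du\in L^s_{\rm loc}$ for every finite $s$. Only this step limits $q$ in terms of $\alpha$. A De Giorgi iteration of the same inequality then bounds $Du$.
\end{itemize}

\section{Results}

\subsection{Basic notation}
We fix $1<p\le q$, $\mu\in[0,1]$, and write $H_\mu(z):=|z|^2+\mu^2$ and $\data:=(n,p,q,\alpha,\nu,L)$. The assumptions on $F$ are those of \cite[Theorem 2]{DM1}: for $z\ne0$ and $\xi\in\R^n$,
\begin{equation}\label{assF}
\begin{cases}
\ F\in C^1(\R^n)\cap C^2(\R^n\setminus\{0\}),\\
\ \nu H_\mu(z)^{p/2}\le F(z)\le LH_\mu(z)^{q/2}+LH_\mu(z)^{p/2},\\
\ \nu H_\mu(z)^{(p-2)/2}|\xi|^2\le D^2F(z)\xi\cdot\xi,\\
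\ |D^2F(z)|\le LH_\mu(z)^{(q-2)/2}+LH_\mu(z)^{(p-2)/2}.
\end{cases}
\end{equation}
They remain valid, with $2L$ in place of $L$, when $q$ is increased.

\begin{definition}
We call $u\in W^{1,1}_{\rm loc}(\Omega)$ a \emph{minimizer} of $\mathcal S$ if $\mathcal S(u,B)<\infty$ and $\mathcal S(u,B)\le\mathcal S(u+\varphi,B)$ for all balls $B\Subset\Omega$ and all $\varphi\in W^{1,1}_0(B)$.
\end{definition}

\subsection{General integrands}
With $\vartheta:=\min\{1,p-1\}$, let
\begin{equation}\label{defd}
\dd\equiv\dd(n,p):=
\begin{cases}
\ (1+\sqrt\vartheta)^2\,\dfrac pn&\text{if }n\le(1+\sqrt\vartheta)p,\\[8pt]
\ 1+\dfrac{\vartheta p}{n-p}&\text{if }n>(1+\sqrt\vartheta)p.
\end{cases}
\end{equation}
For $p\ge2$ this is $4p/n$ if $n\le2p$, and $n/(n-p)$ otherwise.

\begin{theorem}\label{t1}
Let $u$ be a minimizer of the functional $\mathcal S$ in \eqref{model}, under assumptions \eqref{assF} and
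\begin{equation}\label{new}
q\le p+\alpha\,\dd(n,p).
\end{equation}
Assume that \eqref{bdd} holds, or that $u$ is locally bounded. Then $Du$ is locally H\"older continuous in $\Omega$. For concentric balls $B_t\Subset B_r\Subset\Omega$ with $r\le1$,
\begin{equation}\label{est}
\|Du\|_{L^\infty(B_t)}\le\frac c{(r-t)^\chi}\big[\mathcal S(u,B_r)+\osc_{B_r}u+1\big]^\chi,
\end{equation}
where $c$ and $\chi$ depend on $\data$. If the inequality in \eqref{bdd} is strict, the term $\osc_{B_r}u$ can be omitted.
\end{theorem}

\begin{remark}[Comparison of the ranges]
We always have $\dd\ge(1+\sqrt\vartheta)^2p/n>p/n$. Moreover, $q/p\le1+\alpha/n$ implies \eqref{bdd} with strict inequality. So Theorem \ref{t1} strictly enlarges \eqref{old} for all minimizers, with an estimate of the same form. Also $\dd>1$, and $\dd=4p/n>2(p-1)/(n-1)$ when $p>n$. Hence \eqref{new} always includes exponents satisfying \eqref{dp}.
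\end{remark}

\subsection{Gap bounds independent of the H\"older exponent}
We consider two classes of integrands. In the first, there is $A\ge2$ such that
\begin{equation}\label{D}
F(2z)\le A[F(z)+1]\quad\text{and}\quad F(z/A)\le\frac{F(z)}{2A}+A\qquad\text{for all }z\in\R^n.
\end{equation}
These are the $\Delta_2$ and $\nabla_2$ conditions at infinity. They concern only the size of $F$. For instance, they hold whenever $1+F$ is comparable to $1+|z|^s$ with $s>1$, or to $1+|z|^p+\sum_i|z_i|^{q_i}$ with $q_i>1$. In the second class no doubling is required, and
\begin{equation}\label{Rad}
F(z)=f(|z|).
\end{equation}

\begin{theorem}\label{t2}
If $F$ satisfies \eqref{assF} and one of \eqref{D}, \eqref{Rad}, then Theorem \ref{t1} holds without assumption \eqref{new}. Under \eqref{D} the constants also depend on $A$. Thus, for every $\alpha\in(0,1]$:
\begin{itemize}
\item locally bounded minimizers have locally H\"older continuous gradient for all $1<p\le q<\infty$;
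\item every minimizer has locally H\"older continuous gradient if \eqref{bdd} holds.
\end{itemize}
If $q\ge2$ and \eqref{bdd} fails, there is an integrand satisfying \eqref{assF} and \eqref{D} with a minimizer that is not locally bounded.
\end{theorem}

The last assertion is a version of the examples in \cite{Gia,Mar,Hong}. That \eqref{bdd} implies local boundedness is due, for doubling integrands, to Hirsch \& Sch\"affner \cite{HS}. For orthotropic functionals without coefficients, a Lipschitz bound for bounded minimizers with no gap condition was proved by Bousquet \& Brasco \cite{BB}.

\begin{corollary}\label{c1}
Let $u$ be a minimizer covered by the regularity assertions of Theorem \ref{t1} or Theorem \ref{t2}. If $\mu>0$, $F\in C^2(\R^n)$ and $\alpha<1$, then $u\in C^{1,\alpha}_{\rm loc}(\Omega)$.
\end{corollary}

\subsection{A counterexample}
The additional assumptions in Theorem \ref{t2} cannot be dropped.

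\begin{theorem}\label{t3}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $n\ge2$, $1<p<q$ and
\[
0<\alpha\le c_0\min\{1,\,q/p-1\}.
\]
Then, for suitable $\nu,L$, there are $F\in C^\infty(\R^n)$ satisfying \eqref{assF} with $\mu=1$, a coefficient $\cc$ as in \eqref{model}, and a bounded, continuous minimizer $u\in W^{1,q}(B_1)$ of $\mathcal S$ whose gradient is unbounded in every neighbourhood of the origin.
\end{theorem}

\begin{remark}[What remains open]
Let $q_*(n,p,\alpha)$ be the supremum of those $q$ for which all bounded minimizers are locally Lipschitz under \eqref{model} and \eqref{assF}. Theorems \ref{t1} and \ref{t3} give
\[
\dd(n,p)\,\alpha\le q_*-p\le p\alpha/c_0\qquad\text{for }\alpha\le c_0.
\]
So $q_*-p$ is comparable to $\alpha$, with constants depending only on $p$. In the plane, $q_*/p-1$ is comparable to $\alpha$ with absolute constants. We do not determine $q_*$ exactly, and we do not claim that $\dd$ is optimal.
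\end{remark}

\section{Preliminary facts and notation}

The letter $c\ge1$ denotes constants depending on $\data$, and on $A$ when \eqref{D} is assumed. The integrand $F$ is convex, and
\begin{equation}\label{growth}
\nu|z|^p\le F(z)\le c(1+|z|)^q,\qquad|DF(z)|\le c(1+|z|)^{q-1}.
\end{equation}
For $z,w\in\R^n$ and a compact convex set $K$, we put
\[
\BB(z,w):=F(z)-F(w)-DF(w)\cdot(z-w),\qquad G_K(z):=\min_{w\in K}\BB(z,w).
\]
Then $G_K\ge0$, and $G_K=0$ on $K$. Recall that, for $s>1$,
\[
\int_0^1(1-t)H_\mu(w+t(z-w))^{(s-2)/2}\dt\approx(\mu+|z|+|w|)^{s-2}.
\]
Taylor's formula and \eqref{assF} therefore give
\begin{equation}\label{breg}
\frac1c(\mu+|z|+|w|)^{p-2}|z-w|^2\le\BB(z,w)\le c\sum_{s\in\{p,q\}}(\mu+|z|+|w|)^{s-2}|z-w|^2.
\end{equation}

\begin{lemma}\label{slope}
Let $\kappa:=\min\{2,q\}$, $M\ge1$ and $p\le b\le q$. If $|w|\le M$ and $F(w)\le M^b$, then $|DF(w)|\le cM^{b-1+(q-b)/\kappa}$.
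\end{lemma}

\begin{proof}
We may assume $DF(w)\ne0$. Let $t:=M^{1-(q-b)/\kappa}\le M$ and $z:=w-tDF(w)/|DF(w)|$. Since $t\le\mu+|z|+|w|\le4M$, \eqref{breg} gives
\[
\BB(z,w)\le c\sum_{s\in\{p,q\}}M^s(t/M)^{\min\{2,s\}}\le cM^b.
\]
Hence $t|DF(w)|=F(w)-F(z)+\BB(z,w)\le cM^b$.
\end{proof}

\begin{lemma}[{\cite[Lemma 7.1]{Giu}}]\label{iter}
Let $C,\gamma>0$ and $a>1$. If $0\le Y_{j+1}\le Ca^jY_j^{1+\gamma}$ for all $j\ge0$, and $0\le Y_0\le C^{-1/\gamma}a^{-1/\gamma^2}$, then $Y_j\to0$.
\end{lemma}

We also use the uniformly elliptic theory \cite{GG,Man}. In the following form it is the case $p=q$ of \cite[Theorem 1 and Corollary 1]{DM2}.

\begin{lemma}\label{classical}
Assume \eqref{model} and \eqref{assF} with $q=p$. Then minimizers have locally H\"older continuous gradient. If moreover $\mu>0$, $F\in C^2(\R^n)$ and $\alpha<1$, they belong to $C^{1,\alpha}_{\rm loc}$.
\end{lemma}

\section{Projections on sets of Lipschitz functions}\label{sproj}

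Let $K\subset\R^n$ be compact and convex, with $\overline B_{\delta_0}(0)\subset K$ for some $\delta_0>0$. Its support function is $h(x):=\max_{z\in K}z\cdot x\ge\delta_0|x|$. For a convex open set $U$, let $\Lip_K(U)$ be the set of Lipschitz functions $v$ with $Dv\in K$ a.e.\ in $U$. Equivalently,
\[
v(x)-v(y)\le h(x-y)\qquad\text{for all }x,y\in U.
\]
This set is convex, and is closed under maxima, minima and uniform limits.

Inequality \eqref{VI} below is the optimality condition for a projection on $\Lip_K$. Part (ii) rests on the principle of \cite{BrS} that a variational inequality can be tested with a resolvent that preserves the constraint. It can also be read as a version, for the cost $h(x-y)$, of the five gradients inequality of optimal transport \cite{DMSV,Cai}.

\begin{lemma}\label{proj}
Let $B$ be a ball, $v\in\Lip_K(B)$, and let $\zeta\in W^{1,1}(B)$ have compact support in $B$. Assume that
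\begin{equation}\label{VI}
\int_B\zeta(\tilde v-v)\dx\le0\qquad\text{for all }\tilde v\in\Lip_K(B).
\end{equation}
Then:
\begin{itemize}
\item[(i)] $Dv\in\partial K$ a.e.\ in $\{\zeta\ne0\}$;
\item[(ii)] $\int_BD\Phi(Dv)\cdot D\zeta\dx\ge0$ for every convex $\Phi\in C^1(\R^n)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $\theta\in(0,1)$ consider the relatively closed set
\[
X_\theta:=\{x\in B:\ v(x)-v(y)\le\theta h(x-y)\text{ for all }y\in B\}.
\]
Suppose $v$ is differentiable at $x$, with $Dv(x)$ in the interior of $K$. There are $\theta_0<1$ and $\ell>0$ such that $v(x)-v(y)\le\theta_0h(x-y)$ for $|x-y|\le\ell$. If $|x-y|>\ell$, splitting the segment at distance $\ell$ from $x$ gives the same inequality with the factor $1-(1-\theta_0)\ell/|x-y|$. Hence $x\in X_\theta$ for some $\theta<1$.

Let $X\subset X_\theta$ be compact. For $s>0$ put
\[
\tilde v(y):=\max\Big\{v(y),\ \max_{x\in X}\,[v(x)+s-h(x-y)]\Big\}\in\Lip_K(B).
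\]
Then $0\le\tilde v-v\le s$, with $\tilde v-v=s$ on $X$, and $\tilde v(y)=v(y)$ if $(1-\theta)\delta_0\dist(y,X)\ge s$. Dividing \eqref{VI} by $s$ and letting $s\to0$ gives $\int_X\zeta\dx\le0$. So $\zeta\le0$ a.e.\ in $\{Dv\notin\partial K\}$. The same argument for $(-v,-\zeta,-K)$ gives the opposite inequality.

(ii) Only the values of $D\Phi$ on $K$ matter, and it suffices to approximate them uniformly. We replace $\Phi$ by a Lipschitz convex function that agrees with it near $K$, mollify, and add a small multiple of $|z|^2$. We may also subtract an affine function, since $\int D\zeta\dx=0$. So we can assume that $\Phi$ is smooth, $\Phi(0)=0$, $D\Phi(0)=0$, and $\lambda I\le D^2\Phi\le\lambda^{-1}I$ for some $\lambda>0$.

Extend $v$ to $\R^n$ by $\inf_{y\in B}[v(y)+h(x-y)]$, and truncate between $\pm(C-\delta_0|x|)_+$ with $C$ large. Then $v\in\Lip_K(\R^n)$ has compact support. For $s>0$, let $v_s$ minimize $\int[\Phi(Dw)+|w-v|^2/(2s)]\dx$ in $W^{1,2}(\R^n)$, so that
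\begin{equation}\label{res}
v_s-s\diver D\Phi(Dv_s)=v.
\end{equation}
Fix $y\ne0$ and let $\varphi:=(v_s(\cdot+y)-v_s-h(y))_+\in W^{1,2}\cap L^1$. Subtract \eqref{res} from its translate and test with $\varphi$. By the monotonicity of $D\Phi$,
\[
\int(v_s(\cdot+y)-v_s)\varphi\dx\le\int(v(\cdot+y)-v)\varphi\dx\le\int h(y)\varphi\dx,
\]
that is, $\int\varphi^2\dx\le0$. Hence $v_s\in\Lip_K(\R^n)$. In particular we can test \eqref{res} with $\zeta$, and \eqref{VI} gives
\[
s\int_BD\Phi(Dv_s)\cdot D\zeta\dx=\int_B\zeta(v-v_s)\dx\ge0.
\]
Comparing $v_s$ with $v$ shows that $\int\Phi(Dv_s)\dx\le\int\Phi(Dv)\dx$, and that $v_s\to v$ in $L^2$ as $s\to0$. So $Dv_s\to Dv$ weakly in $L^2$, and then strongly by the uniform convexity of $\Phi$. The gradients $Dv_s$ are uniformly bounded, so (ii) follows by dominated convergence along a subsequence.
\end{proof}

\section{Tail inequalities}\label{stail}

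All our gradient estimates come from the next result, which needs no bound on $q/p$.

\begin{proposition}\label{tail}
Let $u$ be a minimizer of $\mathcal S$, and let $B_r\Subset B_R\Subset\Omega$ be concentric balls with $R\le1$. Let $N\in C^1(\R^n)$ be convex with $N\ge F$, let $\Lambda>N(0)$, and put $K:=\{N\le\Lambda\}$. Assume that there are $v_0\in W^{1,\infty}(B_R)$ and $\omega,\delta>0$ such that
\begin{equation}\label{ref}
|u-v_0|\le\omega\quad\text{and}\quad\overline B_\delta(Dv_0)\subset K\qquad\text{a.e.\ in }B_R,
\end{equation}
and
\begin{equation}\label{eps}
\eps:=\frac{3+2L/\nu}{R-r}\Big(\frac\omega\delta\Big)^\alpha\le\frac14.
\end{equation}
If $N=F$, then, with an absolute constant $C$,
\begin{equation}\label{tail1}
\int_{B_r}G_K(Du)\dx\le C\eps\int_{B_R}(F(Du)-\Lambda)_+\dx.
\end{equation}
In general, for every $m\ge2$ and with $T:=\int_{B_R}(N(Du)-\Lambda/2)_+\dx$,
\begin{equation}\label{tail2}
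\int_{B_r}G_K(Du)\dx\le C(n,m)\,\eps\big(T+\Lambda^{1/m}T^{1-1/m}\big).
\end{equation}
\end{proposition}

\begin{proof}
Fix $m\ge2$; for \eqref{tail1} take $m=2$. We may assume that $T$ is finite.

\emph{Step 1: Weights.} Let $\varrho:=\omega/\delta\le1$ and $\cc_\varrho(x):=\sup_{y\in B_R}[\cc(y)-L\varrho^{\alpha-1}|x-y|]$. Then $\cc\le\cc_\varrho\le\cc+L\varrho^\alpha$ and $|D\cc_\varrho|\le L\varrho^{\alpha-1}$. Choose a Lipschitz function $\eta\colon B_R\to[-1,1]$ with $\eta=1$ on $B_r$, $\eta=-1$ near $\partial B_R$, and $|D\eta|\le3/(R-r)$. By \eqref{eps},
\begin{equation}\label{weights}
1-\eps\le\frac{\cc}{\cc_\varrho}\le1,\qquad\frac\omega\eps\Big(|D\eta|+\frac{2|D\cc_\varrho|}{\cc_\varrho}\Big)\le\delta.
\end{equation}
Define
\[
\phi_\pm(x):=\Big(\eta\pm\eps\,\frac{u-v_0}\omega\Big)_+,\qquad\psi_\pm(x,t):=\Big(\eta+2\eps\mp\eps\,\frac{t-v_0}\omega\Big)_+.
\]
If $|t-v_0(x)|\le\omega$, these functions vanish near $\partial B_R$, and
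\begin{equation}\label{order}
0\le\psi_\pm-\phi_\pm\le4\eps,\qquad\psi_\pm\le2,\qquad\psi_\pm\ge1\ \text{ on }B_r.
\end{equation}

\emph{Step 2: The projection.} Put
\[
Z(x,t):=(u-t)_+\psi_+^m-(t-u)_+\psi_-^m,\qquad J(w):=\int_{B_R}\int_{w(x)}^{u(x)}Z(x,t)\dt\dx.
\]
The inner integral is non-negative, and does not increase when $w(x)$ moves towards $u(x)$. So truncating $w$ between $v_0-\omega$ and $v_0+\omega$ does not increase $J$, and it preserves $\Lip_K(B_R)$. By the Arzel\`a--Ascoli theorem, $J$ has a minimizer $v$ in $\Lip_K(B_R)$ with $|v-v_0|\le\omega$. Differentiating $J$ along segments shows that
\[
\zeta:=Z(\cdot,v)
\]
satisfies \eqref{VI}. The function $\zeta$ lies in $W^{1,1}\cap L^\infty$ and has compact support in $B_R$, so Lemma \ref{proj} applies. In particular,
\begin{equation}\label{bdry}
N(Dv)=\Lambda\qquad\text{a.e.\ in }E:=\{\zeta\ne0\}.
\end{equation}
On $E$, let $\pm$ be the sign of $u-v$, and write
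\[
\phi:=\phi_\pm,\qquad\psi:=\psi_\pm(\cdot,v),\qquad\tau:=\eps|u-v|/\omega\le2\eps.
\]
Outside $E$ we have $D\zeta=0$ a.e., while on $E$
\begin{equation}\label{Dzeta}
D\zeta=\psi^m(Du-Dv)+m\psi^{m-1}\tau(y_1-Dv),\qquad y_1:=Dv_0\pm\frac\omega\eps D\eta.
\end{equation}
By \eqref{ref} and \eqref{weights}, $y_1\in K$. Hence $DF(Dv)\cdot(y_1-Dv)\le\Lambda-F(Dv)$, and Lemma \ref{proj}(ii) with $\Phi=F$ gives
\begin{equation}\label{V}
\begin{split}
\int_E\psi^m\BB(Du,Dv)\dx&\le\int_E\psi^m[F(Du)-F(Dv)]\dx\\
&\quad+\int_Em\psi^{m-1}\tau[\Lambda-F(Dv)]\dx.
\end{split}
\end{equation}

\emph{Step 3: Minimality.} Let $\varphi:=[(u-v)_+\phi_+^m-(v-u)_+\phi_-^m]/\cc_\varrho$. By \eqref{order}, $\varphi$ vanishes outside $E$. On $E$,
\begin{gather*}
\cc_\varrho D\varphi=\phi^m(Du-Dv)+m\phi^{m-1}\tau(Du-y_2),\\
y_2:=Dv_0\mp\frac\omega\eps\Big(D\eta-\frac{\phi D\cc_\varrho}{m\cc_\varrho}\Big).
\end{gather*}
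Again $y_2\in K$, so $F(y_2)\le\Lambda$. For small $s>0$, the vector $Du-sD\varphi$ is a convex combination of $Du$, $Dv$ and $y_2$. From $\mathcal S(u,B_R)\le\mathcal S(u-s\varphi,B_R)$ and the convexity of $F$ we get
\begin{equation}\label{U}
\int_Ea_1[F(Du)-F(Dv)]\dx\le\int_Ea_2[\Lambda-F(Du)]\dx,
\end{equation}
where $a_1:=\phi^m\cc/\cc_\varrho$ and $a_2:=m\phi^{m-1}\tau\cc/\cc_\varrho$. By \eqref{weights} and \eqref{order},
\begin{equation}\label{small}
0\le\psi^m-a_1\le(4m+2)\eps\psi^{m-1},\qquad0\le a_2\le2m\eps\psi^{m-1}.
\end{equation}

\emph{Step 4: Conclusion.} On $B_r\setminus E$ we have $u=v$, hence $G_K(Du)=0$ a.e. On $B_r\cap E$ we have $G_K(Du)\le\psi^m\BB(Du,Dv)$. So \eqref{V} and \eqref{U} give
\begin{equation}\label{UV}
\begin{split}
\int_{B_r}G_K(Du)\dx&\le\int_E(\psi^m-a_1)[F(Du)-F(Dv)]\dx\\
&\quad+\int_E\Big(a_2[\Lambda-F(Du)]+m\psi^{m-1}\tau[\Lambda-F(Dv)]\Big)\dx.
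\end{split}
\end{equation}

Suppose $N=F$. By \eqref{bdry}, the right-hand side equals
\[
\int_E(\psi^m-a_1-a_2)[F(Du)-\Lambda]\dx.
\]
Where $\phi>0$ we have $\psi-\phi-\tau=2\eps\mp2\eps(u-v_0)/\omega\ge0$, and hence $a_1+a_2\le(\phi+\tau)^m\le\psi^m$. Where $\phi=0$ we have $a_1=a_2=0$. Together with \eqref{small}, this gives $0\le\psi^m-a_1-a_2\le C\eps$, and \eqref{tail1} follows.

In general we use \eqref{small}, $F\ge0$ and $F\le(N-\Lambda/2)_++\Lambda/2$ in \eqref{UV}, and find
\[
\int_{B_r}G_K(Du)\dx\le C(m)\,\eps\Big(T+\Lambda\int_E\psi^{m-1}\dx\Big).
\]
Now apply Lemma \ref{proj}(ii) with $\Phi=N$. By \eqref{bdry}, \eqref{Dzeta} and $N(y_1)\le\Lambda$, we get $\int_E\psi^m[N(Du)-\Lambda]\dx\ge0$. Therefore $\Lambda\int_E\psi^m\dx\le2^{m+1}T$, and H\"older's inequality gives \eqref{tail2}.
\end{proof}

\section{Theorems \ref{t1}, \ref{t2} and Corollary \ref{c1}}

\subsection{Scaling}\label{scaling}
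With balls as in \eqref{est}, let $x_0\in B_t$ and $\varrho:=r-t$. The function $u(x_0+\varrho x)/\varrho$ is a minimizer for the coefficient $\cc(x_0+\varrho x)$, which still satisfies \eqref{model}. So we may assume that $B_1\equiv B_1(0)\Subset\Omega$ and that $u$ has zero mean on $B_1$. In Sections \ref{scaling}--\ref{slip} we assume that $u$ is bounded, and put
\[
\mathcal E:=1+\int_{B_1}F(Du)\dx+\|u\|_{L^\infty(B_1)}.
\]
We write $X\lesssim Y$ if $X\le c\,\mathcal E^\chi Y$, where $c,\chi$ depend only on $\data$, on $A$, and on the fixed exponents and radii in the statement at hand. Such statements are understood to hold for all minimizers with the given data. Estimate \eqref{est} follows once we show that $\|Du\|_{L^\infty(B_{1/2})}\lesssim1$.

For $s,d\ge1$ consider the statements
\begin{align*}
{\rm P}(s):&\qquad\|Du\|_{L^s(B_R)}\lesssim1\quad\text{for every }R<1,\\
{\rm H}(d):&\qquad|u(x)-u(y)|\lesssim|x-y|^{1-1/d}\ \text{ in }B_R,\quad\text{for every }R<1.
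\end{align*}
Both ${\rm P}(p)$ and ${\rm H}(1)$ hold. By Morrey's embedding, ${\rm P}(s)$ implies ${\rm H}(s/n)$ when $s>n$.

\begin{lemma}\label{holder}
Assume ${\rm H}(d)$, fix $r<R<1$, and let $\overline B_{2\delta}(0)\subset K$. Then \eqref{ref} holds for some $v_0,\omega$ for which $\eps\lesssim\delta^{-\alpha d}$. In particular, \eqref{eps} holds for $\delta\ge\delta_*$, where $\delta_*\lesssim1$.
\end{lemma}

\begin{proof}
If $d=1$, take $v_0=0$ and $\omega=\mathcal E$. If $d>1$, let $H\lesssim1$ be the constant in ${\rm H}(d)$ and let $v_0(x):=\inf_{y\in B_R}[u(y)+\delta|x-y|]$. Then $|Dv_0|\le\delta$ and
\[
0\le u-v_0\le\sup_{t\ge0}\,(Ht^{1-1/d}-\delta t)\le\delta(H/\delta)^d=:\omega.\qedhere
\]
\end{proof}

\subsection{Higher integrability for Theorem \ref{t2}}

\begin{proposition}\label{int2}
Under \eqref{D} or \eqref{Rad}, ${\rm P}(s)$ holds for every $s<\infty$.
\end{proposition}

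\begin{proof}
Let $\lambda\ge1$ be large. In each case we define a function $g_\lambda$ and a set $K=\{F\le\Lambda\}$ such that, for some $c_1\ge2$ independent of $\lambda$,
\begin{equation}\label{glambda}
g_{c_1\lambda}\le2G_K,\qquad(F-\Lambda)_+\le2g_\lambda,\qquad B_{\lambda^{1/q}/c}(0)\subset K.
\end{equation}

Under \eqref{D}, take $g_\lambda:=(F-\lambda)_+$ and $\Lambda:=\lambda$. For $w\in K$, convexity gives $F(w)-DF(w)\cdot w\le F(0)$ and
\begin{align*}
DF(w)\cdot z&=A\,DF(w)\cdot(z/A-w)+A\,DF(w)\cdot w\\
&\le AF(z/A)+AF(2w)\le\tfrac12F(z)+c\lambda.
\end{align*}
So $2G_K\ge F-c_1\lambda$. The inclusion in \eqref{glambda} follows from \eqref{growth}.

Under \eqref{Rad}, $f'$ is continuous and increases strictly from $0$ to $\infty$. Take
\[
g_\lambda(z):=\int_0^{|z|}(f'(t)-\lambda)_+\dt,\qquad\Lambda:=f(M),\quad\text{where }f'(M)=2\lambda.
\]
Then $K=\overline B_M(0)$ and $G_K=g_{2\lambda}$. Moreover, $f'\le2(f'-\lambda)$ on $[M,\infty)$, and $M\ge\lambda^{1/q}/c$ by \eqref{growth}. This proves \eqref{glambda}.

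Now \eqref{tail1}, \eqref{glambda} and Lemma \ref{holder} with $d=1$ give, for $r<R<1$,
\[
\int_{B_r}g_{c_1\lambda}(Du)\dx\lesssim\lambda^{-\alpha/q}\int_{B_R}g_\lambda(Du)\dx.
\]
This holds for $\lambda\ge\lambda_*$, where $\lambda_*\lesssim1$, and it is trivial for $1\le\lambda\le\lambda_*$. Apply it $k$ times, between $k+1$ fixed radii. Since $g_\lambda\le F$, we get
\[
\int_{B_r}g_\lambda(Du)\dx\lesssim\lambda^{-k\alpha/q}\qquad\text{for all }\lambda\ge1
\]
and each fixed $k$. In both cases \eqref{growth} shows that $g_\lambda(z)\ge1$ if $|z|\ge c\lambda^{1/(p-1)}$. The assertion follows.
\end{proof}

\subsection{Higher integrability for Theorem \ref{t1}}
Without \eqref{D}, the function $G_K$ controls $F$ only above a higher power of the level. We compensate by truncating $F$ and $|z|$ at the same time.

\begin{lemma}\label{gain}
Assume ${\rm H}(d)$, where $e:=\alpha d<q-p$. Let $p\le b<b_e:=pq/(q-e)$. Then ${\rm P}(b)$ implies ${\rm P}(s)$ for every
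\[
s<\Sigma(b):=b+\frac{\kappa\,e\,b(b-1)}{q(q-b)},\qquad\kappa=\min\{2,q\}.
\]
\end{lemma}

\begin{proof}
Note that $b_e<q$. Put
\[
\sigma:=\frac{eb}q,\qquad\beta:=1+\frac{q-b}{\kappa(b-1)}.
\]
Then $\sigma>b-p$ and $\Sigma(b)=b+\sigma/(\beta-1)$. Let $N(z):=F(z)+|z|^b$ and $\mathcal N:=N(Du)^{1/b}\ge|Du|$. Let $s_*$ be the supremum of those $s$ for which $\|\mathcal N\|_{L^s(B_R)}\lesssim1$ for all $R<1$. By ${\rm P}(b)$, $s_*\ge b$. Suppose that $s_*<\Sigma(b)$.

Fix $r<R<1$ and take $\Lambda=M^b$ in Proposition \ref{tail}. For large $M$, the set $K$ lies in $\overline B_M(0)$ and contains $B_{M^{b/q}/c}(0)$. So Lemma \ref{holder} gives $\eps\lesssim M^{-\sigma}$. Moreover, $T\lesssim M^{b-s}$ for every $s<s_*$. Since $m$ in \eqref{tail2} is arbitrary, we obtain, for every $s<s_*$,
\begin{equation}\label{GK}
\int_{B_r}G_K(Du)\dx\lesssim M^{b-\sigma-s}\qquad\text{for }M\ge M_*,\quad\text{where }1\le M_*\lesssim1.
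\end{equation}
By \eqref{breg}, $G_K(z)\ge M^p/c$ if $|z|\ge2M$. Hence
\begin{equation}\label{m1}
|B_r\cap\{|Du|>2M\}|\lesssim M^{-s-(\sigma+p-b)}.
\end{equation}

Let $t:=M^\beta$. Lemma \ref{slope} gives $|DF|\le ct^{b-1}$ on $K$, so that
\[
N(z)\le G_K(z)+c_2t^b\qquad\text{if }|z|\le2t.
\]
Thus, where $N(Du)>2c_2t^b$, either $|Du|>2t$ or $G_K(Du)>c_2t^b$. By \eqref{m1} with $t$ in place of $M$, and by \eqref{GK},
\[
|B_r\cap\{\mathcal N>ct\}|\lesssim t^{-s-(\sigma+p-b)}+t^{-b-(s+\sigma-b)/\beta}.
\]
For $s$ close to $s_*$ both decay rates exceed $s_*$, because $\sigma>b-p$ and $\sigma>(\beta-1)(s_*-b)$. This contradicts the definition of $s_*$.
\end{proof}

\begin{proposition}\label{int1}
Under \eqref{new}, ${\rm P}(s)$ holds for every $s<\infty$.
\end{proposition}

\begin{proof}
Increasing $q$, we may assume that $q=p+\alpha\dd$. Recall that $\dd>1$. Suppose ${\rm H}(d)$ holds for some $d\in[1,\dd)$, and let $e=\alpha d$. On $[p,b_e)$ the function $\Sigma(b)-b$ has a positive lower bound. Starting from ${\rm P}(p)$, Lemma \ref{gain} therefore gives ${\rm P}(b)$ for all $b<b_e$, and then ${\rm P}(s)$ for all $s<\Sigma(b_e)$.

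We have $b_e/(q-b_e)=p/(q-p-e)$ and
\[
\kappa\Big(1-\frac1{b_e}\Big)>\min\{2,p\}\Big(1-\frac1p\Big)\ge\vartheta.
\]
Using also $q(q-p-e)+ep=(q-p)(q-e)$, we find
\begin{equation}\label{Sigma}
\Sigma(b_e)>(1-\vartheta)p+\vartheta b_e\Big(1+\frac{ep}{q(q-p-e)}\Big)=p+\frac{\vartheta pd}{\dd-d}.
\end{equation}
We claim that the last quantity is at least $nd$. This is clear if $nd\le p$. Otherwise put $y:=nd/p-1>0$. The claim then reads
\[
\dd\le\frac pn(1+y)\Big(1+\frac\vartheta y\Big).
\]
It holds because \eqref{defd} is the minimum of the right-hand side over all $y>0$ with $y\ge n/p-1$.

Let $d_*$ be the supremum of those $d\in[1,\dd)$ for which ${\rm H}(d)$ holds. Suppose $d_*<\dd$. Since $\Sigma(b_e)$ is continuous in $d$, and exceeds $nd_*$ at $d=d_*$, ${\rm P}(s)$ holds for some $s>nd_*$. Then ${\rm H}(s/n)$ holds, a contradiction. So $d_*=\dd$, and we conclude by letting $d\uparrow\dd$ in \eqref{Sigma}.
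\end{proof}

\subsection{Lipschitz bounds}\label{slip}

\begin{proposition}\label{lip}
If ${\rm P}(s)$ holds for every $s<\infty$, then $\|Du\|_{L^\infty(B_{1/2})}\lesssim1$.
\end{proposition}

\begin{proof}
Let $Y(r,\Lambda):=\int_{B_r}(F(Du)-\Lambda)_+\dx$ and $\gamma:=\alpha/(4n)$. We claim that, for some $\chi_0\equiv\chi_0(\data)>0$,
\begin{equation}\label{DG}
Y(r,\Lambda+3\tau)\lesssim(\Lambda/\tau)^{\chi_0}\,Y(r+2\tau,\Lambda)^{1+\gamma},
\end{equation}
uniformly for $1/2\le r<r+2\tau\le3/4$ and $\Lambda\ge F(0)+1$.

Write $Y:=Y(r+2\tau,\Lambda)$, which we may assume positive, and define $\ell$ by $|B_\ell|=Y/\tau$. The left-hand side of \eqref{DG} is at most $Y$. So the claim is trivial if $\ell>\tau$, since then $Y\ge\tau^{n+1}/c$.

If $\ell\le\tau$, let $v_0(x)$ be the mean of $u$ on $B_\ell(x)$, for $x\in B_{r+\tau}$. Jensen's inequality gives $F(Dv_0)\le\Lambda+\tau$. By \eqref{growth} and ${\rm H}(2)$, condition \eqref{ref} holds with
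\[
R=r+\tau,\qquad K=\{F\le\Lambda+2\tau\},\qquad\delta=\frac\tau{c\Lambda^q},\qquad\omega\lesssim\ell^{1/2}.
\]
Hence $\eps\lesssim(\Lambda/\tau)^{q+3}Y^{2\gamma}$. If $\eps>1/4$, the claim is again trivial. Otherwise \eqref{tail1} gives
\begin{equation}\label{DG1}
\int_{B_r}G_K(Du)\dx\lesssim(\Lambda/\tau)^{q+3}Y^{1+2\gamma}.
\end{equation}

Let $F(z)\ge\Lambda+3\tau$ and $w\in K$. By \eqref{growth},
\[
1/c\le\mu+|z|+|w|\le cF(z),\qquad\tau\le F(z)-F(w)\le cF(z)^q|z-w|.
\]
So \eqref{breg} gives $G_K(z)\ge\tau^2F(z)^{-2q-1}/c$. Define $\theta\in(0,1)$ by $(1-\theta)(1+2\gamma)=1+\gamma$. Then $F(z)\le c\tau^{-2}G_K(z)^{1-\theta}F(z)^{2q+2}$, and H\"older's inequality yields
\[
Y(r,\Lambda+3\tau)\le\frac c{\tau^2}\Big(\int_{B_r}G_K(Du)\dx\Big)^{1-\theta}\Big(\int_{B_{3/4}}F(Du)^{(2q+2)/\theta}\dx\Big)^\theta.
\]
The last factor is $\lesssim1$, so \eqref{DG} follows from \eqref{DG1}.

Now let $\tau_j:=2^{-j-4}$, $r_0:=3/4$, $r_{j+1}:=r_j-2\tau_j$, $\Lambda_{j+1}:=\Lambda_j+3\tau_j$ and $Y_j:=Y(r_j,\Lambda_j)$. By \eqref{DG},
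\[
Y_{j+1}\lesssim\Lambda_0^{\chi_0}2^{j\chi_0}Y_j^{1+\gamma},
\]
while ${\rm P}(s)$ for large $s$ gives $Y_0\lesssim\Lambda_0^{-1-\chi_0/\gamma}$. So Lemma \ref{iter} applies for a suitable $\Lambda_0\lesssim1$, and $F(Du)\le\Lambda_0+1$ a.e.\ in $B_{1/2}$.
\end{proof}

\subsection{Local boundedness}
The argument here is that of Hirsch \& Sch\"affner \cite{HS}. We include it because their statement assumes a doubling condition.

\begin{proposition}\label{bounded}
Let $u$ be a minimizer with zero mean on $B_1\Subset\Omega$. If \eqref{bdd} holds, then $u\in L^\infty(B_{1/2})$. If the inequality in \eqref{bdd} is strict, then $\|u\|_{L^\infty(B_{1/2})}\le c[1+\mathcal S(u,B_1)]^\chi$, with $c,\chi$ depending on $\data$.
\end{proposition}

\begin{proof}
We may assume $q>p$. It is enough to bound $u$ from above, since $-u$ is a minimizer for $F(-z)$. Let $1/2\le r<R\le1$, $k\ge0$, $w:=(u-k)_+$ and $J(k,R):=\int_{B_R}(w^p+|Dw|^p)\dx$.

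Let $\eta$ be a Lipschitz cut-off function between $B_r$ and $B_R$. Where $u>k$ and $\eta>0$, the gradient of $u-\eta^qw$ is $(1-\eta^q)Du+\eta^q(-qwD\eta/\eta)$. Minimality, convexity and \eqref{growth} give
\begin{equation}\label{cacc}
\int_{B_r}|Dw|^p\dx\le c|B_R\cap\{u>k\}|+c\int_{B_R}w^q|D\eta|^q\dx.
\end{equation}
Let $I$ be the set of $t\in(r,R)$ with $\int_{\partial B_t}(w^p+|Dw|^p)\le2J(k,R)/(R-r)$. Then $|I|\ge(R-r)/2$. Choose $\eta(x):=|I\cap(|x|,R)|/|I|$. By \eqref{bdd}, $W^{1,p}(\partial B_t)$ embeds in $L^q(\partial B_t)$. So the last integral in \eqref{cacc} is at most $c(R-r)^{-2q}J(k,R)^{q/p}$.

Fix $s\in(p,q]$ such that $W^{1,p}(B_1)$ embeds in $L^s(B_1)$. If $0\le h<k\le h+1$, then $1+w^p\le2(k-h)^{-s}(u-h)^s$ on $\{u>k\}$. If also $J(h,R)\le1$, we obtain
\[
J(k,r)\le c\big[(k-h)^{-q}+(R-r)^{-2q}\big]J(h,R)^{s/p}.
\]
By Lemma \ref{iter} there is $\eps_0\equiv\eps_0(\data)>0$ such that $J(h,3/4)\le\eps_0$ implies $u\le h+1$ in $B_{1/2}$. Since $J(h,3/4)\to0$ as $h\to\infty$, the first assertion follows.

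In the strict case, pick $q_1>q$ still satisfying \eqref{bdd}. Use \eqref{cacc} with $k=h\ge1$, $r=3/4$, $R=1$, and with the set $I$ built from $u_+$. Since $w^q\le h^{q-q_1}u_+^{q_1}$,
\[
J(h,3/4)\le c\,(h^{p-s}+h^{q-q_1})\big(1+\|u\|_{W^{1,p}(B_1)}\big)^{q_1}.
\]
By Poincar\'e's inequality we can take $h=c[1+\mathcal S(u,B_1)]^\chi$.
\end{proof}

\subsection{Gradient H\"older continuity}
The scaling of Section \ref{scaling} and Propositions \ref{int2}--\ref{bounded} show that $u$ is locally Lipschitz. They also give \eqref{est} in all the cases stated in Theorems \ref{t1} and \ref{t2}.

Let $|Du|\le M$ on a ball $B\Subset\Omega$, with $M\ge1$. Choose $\eta\in C^\infty_c(B_{3M})$ with $0\le\eta\le1$ and $\eta=1$ on $B_{2M}$. Choose a convex $g\in C^2([0,\infty))$ with $g=0$ on $[0,M]$ and $g''(t)=t^{p-2}$ for $t\ge3M/2$. For large $C$, the integrand
\[
\tilde F(z):=\eta(z)F(z)+Cg(|z|)
\]
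satisfies \eqref{assF} with $q=p$ and new constants $\nu,L$. It agrees with $F$ on $\overline B_M(0)$. So $u$ solves $\diver(\cc D\tilde F(Du))=0$ in $B$, and by convexity it is a minimizer for $\tilde F$. Lemma \ref{classical} now completes the proofs of Theorem \ref{t1}, of the regularity part of Theorem \ref{t2}, and of Corollary \ref{c1}.

\subsection{Optimality, and proof of Theorem \ref{t2} concluded}
Let $q\ge2$ and assume that \eqref{bdd} fails. The integrand $F(z):=|z|^p+|z_n|^q$ satisfies \eqref{assF} with $\mu=0$, and \eqref{D}. Take $\cc\equiv1$ and $\Omega=B_1$. Writing $x=(x',x_n)$, let
\[
w(x):=a|x'|^{-b}e^{x_n},\qquad b:=\frac p{q-p},\quad a>0.
\]
Since $(b+1)p=bq<n-1$, the function $w$ has finite energy. Off the axis $\{x'=0\}$,
\[
|\diver(|Dw|^{p-2}Dw)|\le cw^{p-1}|x'|^{-p}\le ca^{p-q}w^{q-1},\qquad\partial_n[(\partial_nw)^{q-1}]=(q-1)w^{q-1}.
\]
So $\diver DF(Dw)\ge0$ there if $a$ is large.

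Let $u$ minimize the energy in $w+W^{1,1}_0(B_1)$. Test the last inequality with $\eta_\ell(x')\min\{(w-u)_+,k\}$, where $0\le\eta_\ell\le1$, $\eta_\ell=0$ for $|x'|\le\ell$, $\eta_\ell=1$ for $|x'|\ge2\ell$, and $|D\eta_\ell|\le2/\ell$. The term containing $D\eta_\ell$ is at most $ck\|Dw\|_{L^p}^{p-1}\ell^{(n-1-p)/p}$. Also, $DF(Dw)\cdot(Du-Dw)$ is integrable. Letting $\ell\to0$ and then $k\to\infty$ gives $\int_{\{w>u\}}DF(Dw)\cdot(Du-Dw)\dx\ge0$. Comparing $u$ with $\max\{u,w\}$, we get
\[
\int_{\{w>u\}}\BB(Du,Dw)\dx\le\int_{\{w>u\}}[F(Du)-F(Dw)]\dx\le0.
\]
Hence $u\ge w$, and $u$ is not locally bounded. \qed

\section{Theorem \ref{t3}}

We add to $H_1^{p/2}$ a sequence of smoothed creases, perpendicular in turn to the first and to the second coordinate direction. We then push the gradient to infinity on nested squares, in the spirit of staircase laminates \cite{Far}. At each step the coefficient is recovered from a transport equation. The large flux created by one crease makes it possible to cross the next with only a small change in the coefficient.

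We may assume $q\le2p$, since \eqref{assF} persists when $q$ is increased. In this section $C,C_0,C_1$ are absolute constants, and $c$ depends on $n,p,q$. The number $M_0$ will be taken large in terms of $n,p,q$. For $k\ge0$ put
\begin{gather*}
g:=\frac{q-p}2,\qquad\beta:=1+\frac g{2p}\le\frac54,\qquad M_k:=M_0^{\beta^k},\\
\delta_k:=M_k^{1-g},\qquad S_k:=M_k^{p-1+g},\qquad\eps_k:=M_k^{-g/3}.
\end{gather*}
We assume $\delta_k\le M_k/100$ and $M_{k+1}\ge100M_k$. Note that
\begin{equation}\label{ratio}
M_{k+1}^{p-1}/S_k\le M_k^{-g/2}\le M_{k+1}^{-2g/5}.
\end{equation}

\subsection{The integrand}
Fix a convex $W\in C^\infty(\R)$ with $W(t)=t_+$ for $|t|\ge1$. Let $i(k)=1$ for odd $k$, and $i(k)=2$ for even $k$. Define
\begin{gather*}
\tau_k(z):=\delta_k\Big[1+W\Big(\frac{|z|}{M_k}-9\Big)\Big],\qquad W_k(z):=S_k\tau_k(z)\,W\Big(\frac{z_{i(k)}-M_k}{\tau_k(z)}\Big),\\
F(z):=(1+|z|^2)^{p/2}+\sum_{k\ge0}W_k(z).
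\end{gather*}
The function $(t,s)\mapsto sW(t/s)$ is convex and non-decreasing in $s>0$. Its gradient is bounded by $C$ and its Hessian by $C/s$. The function $\tau_k$ is smooth, convex and comparable to $\delta_k(1+|z|/M_k)$, with $|D\tau_k|\le1$ and $|D^2\tau_k|\le c/\tau_k$. Therefore $W_k$ is smooth, convex and non-negative, and
\[
|D^2W_k(z)|\le\frac{cS_k}{\tau_k(z)}\le\frac{cM_k^{q-1}}{M_k+|z|}.
\]
Moreover, $W_k(z)=0$ if $|z|\le M_k/2$. Summing over the indices with $M_k\le2|z|$ gives $\sum_k|D^2W_k(z)|\le c(1+|z|)^{q-2}$. It follows that $F$ is smooth and satisfies \eqref{assF} with $\mu=1$.

The minimizer and the coefficient will depend only on $(x_1,x_2)$. Until the last paragraph of the proof we therefore restrict $F$ to $\R^2\times\{0\}\equiv\R^2$.

For $k\ge1$, we say that $s$ belongs to \emph{stage $k$} if $M_k-2\delta_k\le s<M_{k+1}-2\delta_{k+1}$. To such an $s$ we attach the box $\mathcal Z:=\{z\in\R^2:|z_i-s|\le d_i,\ i=1,2\}$, where:
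\begin{itemize}
\item[(a)] if $s\le M_k+2\delta_k$, then $d_{i(k)}:=\delta_k$ and $d_{i(k-1)}:=M_k/4$;
\item[(b)] otherwise, $d_1=d_2:=\frac12\min\{s-M_k,\,M_{k+1}-s\}$.
\end{itemize}

\begin{lemma}\label{box}
On $\mathcal Z$ we have $\partial_1F,\partial_2F\ge1$ and $|z|\le2M_{k+1}$. The function $G(\xi):=F(s+d_1\xi_1,s+d_2\xi_2)$ satisfies
\[
|D^2G|+|D^3G|\le\eps_k|DG(0)|\qquad\text{on }[-1,1]^2.
\]
\end{lemma}

\begin{proof}
Let $z\in\mathcal Z$. Its coordinates lie in $[s/2,3s/2]$ and are at most $M_{k+1}$. So $|z|\le2M_{k+1}$ and $|z|\le4\min\{z_1,z_2\}$.

We have $|z_{i(l)}-M_l|\ge\delta_l$ for every $l$, except possibly for $l=k$ in case (a). This implies $|z_{i(l)}-M_l|\ge\tau_l(z)$. Indeed, $\tau_l(z)=\delta_l$ if $|z|\le8M_l$, and otherwise $z_{i(l)}-M_l\ge|z|/8\ge\tau_l(z)$. Hence on $\mathcal Z$:
\begin{itemize}
\item $W_l=0$ for $l>k$;
\item $W_l=S_l(z_{i(l)}-M_l)$ for $l<k$, and also for $l=k$ in case (b);
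\item $W_k=M_k^pW((z_{i(k)}-M_k)/\delta_k)$ in case (a).
\end{itemize}
In particular $\partial_iF\ge s^{p-1}/c\ge1$. Furthermore,
\begin{align*}
&|DG(0)|\ge S_{k-1}M_k/4,&&|D^2G|+|D^3G|\le cM_k^p&&\text{in case (a)},\\
&|DG(0)|\ge S_kd_1,&&|D^2G|+|D^3G|\le cd_1M_{k+1}^{p-1}&&\text{in case (b)}.
\end{align*}
We conclude by \eqref{ratio}, taking $M_0$ large.
\end{proof}

\subsection{One step}
Call $w\in C^\infty(\R^2)$ \emph{admissible} if it is affine outside a compact set and both components of $X_w:=DF(Dw)$ are at least $1$. Both coordinates increase along the flow $\Phi_t$ of $X_w$. The function
\[
\gamma_w(x):=-\int_{-\infty}^0(\diver X_w)(\Phi_t(x))\dt
\]
is smooth and vanishes where $x_1+x_2$ is sufficiently negative. It satisfies
\begin{equation}\label{transport}
X_w\cdot D\gamma_w=-\diver X_w,\qquad\text{that is,}\qquad\diver(e^{\gamma_w}X_w)=0.
\end{equation}
We write $Q_r:=[-r,r]^2$.

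\begin{lemma}\label{move}
There is an absolute constant $C_0\ge2$ with the following property. Let $s$ belong to stage $k$, and put $d:=\min\{d_1,d_2\}$ and $\theta:=d/\max\{d_1,d_2\}$. Let $w$ be admissible, with $|\gamma_w|\le1/2$ and $|Dw|\le2M_{k+1}$ on $\R^2$. Assume that
\begin{equation}\label{inv}
Dw=(s,s)\quad\text{and}\quad r|D\gamma_w|\le\eps_k\qquad\text{on }Q_r.
\end{equation}
Let $0\le s'-s\le d/C_0$ and $r':=\theta r/C_0$. Then there is an admissible $w'$, equal to $w$ outside $Q_r$ and with $Dw'\in\mathcal Z$ on $Q_r$, such that \eqref{inv} holds for $(w',s',r')$. Moreover, $\lambda:=\gamma_{w'}-\gamma_w$ satisfies
\begin{equation}\label{incr}
|\lambda|\le C\eps_k,\qquad|D\lambda|\le c\,\eps_kM_{k+1}^q/r'\qquad\text{on }\R^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell_i:=rd/d_i\in[\theta r,r]$ and $y_i:=x_i/\ell_i$. Let $\mathcal R\subset Q_r$ be the rectangle on which $y\in Q_1$. Fix $\eta\in C^\infty_c((-1,1)^2)$ with $\eta=1$ on $Q_{1/2}$, and put
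\[
w':=w+rd\,U(y),\qquad U(y):=(s'-s)\Big(\frac{y_1}{d_1}+\frac{y_2}{d_2}\Big)\eta(y).
\]
If $C_0$ is large, then $\|U\|_{C^3}\le1$. On $Q_r$ we have $\partial_iw'=s+d_i\partial_iU$. Hence $Dw'\in\mathcal Z$ there, $w'$ is admissible by Lemma \ref{box}, and $Dw'=(s',s')$ on $Q_{r'}$.

\emph{Inside $\mathcal R$.} In the variables $y$, equation \eqref{transport} for $w'$ reads
\[
Y\cdot D_y\gamma_{w'}=-\diver_yY,\qquad Y:=\frac{DG(DU)}{|DG(0)|}.
\]
By Lemma \ref{box}, $Y$ is within $C\eps_k$ of a constant unit vector in $C^2(Q_1)$. So its orbits cross $Q_1$ in time at most $C$. They enter through the sides $y_1=-1$ or $y_2=-1$. Near these sides $\gamma_{w'}=\gamma_w$, because backward orbits starting there miss the support of $w'-w$. By \eqref{inv}, $|D_y\gamma_w|\le\eps_k$ on $Q_1$.

Along an orbit of $Y$, the vector $P:=D_y\gamma_{w'}$ satisfies $\dot P=-(DY)^{\rm T}P-D\diver Y$. Gronwall's lemma gives $|D_y\gamma_{w'}|\le C\eps_k$ on $Q_1$, with $C$ independent of $C_0$. Hence $|\lambda|+|D_y\lambda|\le C\eps_k$ there. For large $C_0$ we conclude that
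\begin{equation}\label{inside}
|\lambda|\le C\eps_k,\qquad|D\gamma_{w'}|+|D\lambda|\le\frac{C\eps_k}{\theta r}\le\frac{\eps_k}{r'}\qquad\text{on }\mathcal R.
\end{equation}
In particular, \eqref{inv} holds for $(w',s',r')$.

\emph{Outside $\mathcal R$.} The field $V:=e^{\gamma_w}X_w$ is divergence free, and $1/2\le|V|\le cM_{k+1}^q$. Off the support of $w'-w$, \eqref{transport} gives $V\cdot D\lambda=0$. So there $D\lambda=aV^\perp$ for a smooth function $a$, and taking the curl gives $V\cdot Da=0$. Thus $\lambda$ and $|D\lambda|/|V|$ are constant along arcs of orbits that miss this support.

The backward orbit of a point outside $\mathcal R$ either reaches $\partial\mathcal R$, or reaches a half-plane where $\lambda\equiv0$ without meeting $\mathcal R$. In both cases \eqref{incr} follows, using \eqref{inside} in the first.
\end{proof}

\subsection{Iteration}
Let $r_k:=M_k^{-C_1p}$, with $C_1\ge3$ to be chosen. We construct admissible functions $w_k$ that satisfy the assumptions of Lemma \ref{move} with $s=M_k-2\delta_k$ and $r=r_k$. We start from $w_1:=(M_1-2\delta_1)(x_1+x_2)$, for which $\gamma_{w_1}=0$. The bound $|\gamma_w|\le1/2$ will be checked in \eqref{sum}, and the bound on $|Dw|$ is preserved by Lemma \ref{box}.

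Given $w_k$, apply Lemma \ref{move} repeatedly, with
\[
s':=\min\{s+d/C_0,\ M_{k+1}-2\delta_{k+1}\},
\]
until $s'=M_{k+1}-2\delta_{k+1}$. Call the result $w_{k+1}$. There are at most $4C_0+1$ steps of type (a), each with $\theta=4M_k^{-g}$. The steps of type (b) have $\theta=1$. Each of them, except the last, either multiplies $s-M_k$ by $1+1/(2C_0)$ or multiplies $M_{k+1}-s$ by $1-1/(2C_0)$. Since $\beta-1\le g$, the total number of steps is at most
\[
C+C\log\frac{M_{k+1}}{\delta_k}+C\log\frac{M_{k+1}}{\delta_{k+1}}\le Cg\log M_k.
\]
So the final radius $\tilde r_k$ is at least $M_k^{-Cg}r_k$. On the other hand, $r_{k+1}=M_k^{-C_1g/2}r_k$. We fix $C_1$ so large that $r_{k+1}\le\eps_{k+1}\tilde r_k$. Then $w_{k+1}$ satisfies \eqref{inv} at the start of stage $k+1$.

In every step of stage $k$ we have $r'\ge r_{k+1}$. Interpolating in \eqref{incr},
\[
\|\lambda\|_{C^{0,\alpha}(\R^2)}\le c\,\eps_k\big(M_{k+1}^q/r_{k+1}\big)^\alpha\le cM_k^{-g/3+\alpha\beta(C_1+2)p}.
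\]
Put $c_0:=1/[30(C_1+2)]$. Since $\alpha\le2c_0g/p$, the last exponent is at most $-g/4$. The sum of these norms over all steps is therefore at most
\begin{equation}\label{sum}
c\sum_{k\ge1}M_k^{-g/4}\log M_k\le\frac12
\end{equation}
if $M_0$ is large. By induction, $|\gamma_w|\le1/2$ at every step, so the construction never stops. Moreover, $\gamma_{w_k}$ converges in $C^{0,\alpha}(\R^2)$ to some $\gamma$. The coefficient $\cc:=e^\gamma$ is $\alpha$-H\"older continuous, and $1/2\le\cc\le2$.

\subsection{Proof of Theorem \ref{t3} concluded}
The function $w_{k+1}-w_k$ is supported in $Q_{r_k}$, and its gradient is bounded by $4M_{k+1}$. Also $r_kM_{k+1}^q\le M_k^{-p/2}$. So $w_k$ converges to a function $u$, uniformly and in $W^{1,q}_{\rm loc}(\R^2)$. On $Q_{\tilde r_k}\setminus Q_{r_{k+1}}$ we have $u=w_{k+1}$, and hence $|Du|\ge M_{k+1}$. Thus $Du$ is unbounded in every neighbourhood of the origin.

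Now regard $u$ and $\cc$ as functions on $\R^n$. By \eqref{growth} we can pass to the limit in \eqref{transport}, which gives
\[
\diver(\cc DF(Du))=0\ \text{ in }\R^n,\qquad DF(Du)\in L^{q/(q-1)}_{\rm loc}(\R^n).
\]
It remains to check minimality. Let $B\Subset B'$ be balls, and let $\varphi\in W^{1,1}_0(B)$, extended by zero, satisfy $F(Du+D\varphi)\in L^1(B)$. Denote mollification at a small scale $\ell$ by a subscript. Jensen's inequality, convexity, and the equation tested with $\varphi_\ell$ give
\begin{align*}
\int_{B'}\cc\,[F(Du+D\varphi)]_\ell\dx&\ge\int_{B'}\cc F(Du_\ell+D\varphi_\ell)\dx\\
&\ge\int_{B'}\cc\,[F(Du)+DF(Du)\cdot(Du_\ell-Du)]\dx.
\end{align*}
Letting $\ell\to0$ yields $\mathcal S(u+\varphi,B)\ge\mathcal S(u,B)$. \qed

\end{document}
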